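\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sq}{\square^{\rm fin}_{\lambda,D}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\title{On the universality of regular ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda$ be a regular cardinal and $D$ a regular ultrafilter on
$\lambda$. We prove in ZFC that $M^\lambda/D$ is $\lambda^{++}$-universal
for every model $M$ in a vocabulary of cardinality $\le\lambda$. This is
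Conjecture 19 of Chang and Keisler for all regular cardinals. If also
$2^\lambda=\lambda^+$, then elementarily equivalent models of cardinality
$\le\lambda^+$ in such a vocabulary have isomorphic ultrapowers by $D$.
Our second result concerns regular filters. For these the corresponding
embedding theorem follows from $\square_\lambda$, with no assumption on
cardinal arithmetic, but it fails at $\aleph_1$ in Mitchell's model. Its
failure at $\aleph_1$ is equiconsistent with a Mahlo cardinal. This proves
a conjecture of Kennedy, Shelah and V\"a\"an\"anen.
\end{abstract}

\section{Introduction}

Let $D$ be a regular ultrafilter on $\lambda$ and $M$ an infinite model in
a vocabulary of cardinality $\le\lambda$. By a theorem of Keisler,
$M^\lambda/D$ is $\lambda^+$-universal. Conjecture 19 of \cite{CK} says
that it is even $\lambda^{++}$-universal: every model of cardinality
$\le\lambda^+$ elementarily equivalent to $M$ embeds elementarily into it.
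Conjecture 18 says that $M^\lambda/D\cong N^\lambda/D$ whenever $M\equiv N$
have cardinality $\le\lambda$.

Kennedy and Shelah \cite{KS1} proved Conjecture 19, and under
$2^\lambda=\lambda^+$ also Conjecture 18, from the transfer principle
$\langle\aleph_0,\aleph_1\rangle\to\langle\lambda,\lambda^+\rangle$. This
principle holds if $\lambda^{<\lambda}=\lambda$ \cite{Ch}, but can fail at
$\aleph_1$ \cite{Mi}. Their proofs apply to all regular filters and go
through a combinatorial statement, named $\sq$ in \cite{KS2}. Kennedy,
Shelah and V\"a\"an\"anen \cite{KSV1} showed that $\sq$ fails for some
regular ultrafilters on singular cardinals above a strongly compact
cardinal, and derived counterexamples to both conjectures there. At regular
cardinals the best result known to us is in \cite{KSV2}, where $\sq$ is
proved in ZFC for the \emph{doubly$^+$ regular} filters; Hyttinen \cite{Hy}
had treated filters obtained from semigood ones. It is also shown in
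\cite{KSV2} that, if $2^\lambda=\lambda^+$, not every regular ultrafilter
is doubly regular. The general case was left open, already for
$\lambda=\aleph_1$.

In the first part of this paper we prove $\sq$ in ZFC for \emph{every}
regular ultrafilter on \emph{every} regular cardinal. So Conjecture 19 is
true at all regular cardinals (Corollary~\ref{univ}). The last section
draws the consequences for Ehrenfeucht--Fra\"\i ss\'e games, and gives
Conjecture 18 at regular $\lambda$ from $2^\lambda=\lambda^+$ alone.

In the second part we ask whether the same can be done for all regular
filters, which is the generality of \cite{KS1}. We show that
$\square_\lambda$ suffices, whatever the cardinal arithmetic
(Theorem~\ref{square}), and that some hypothesis is needed: in Mitchell's
model the embedding theorem of \cite{KS1} fails for every filter on
$\omega_1$ generated by $\aleph_1$ sets (Theorem~\ref{mitchell}). This
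proves Conjecture 1 of \cite{KSV2}, which predicts a consistent failure of
$\sq$ for a regular filter generated by $\lambda$ sets on a regular
$\lambda$. Conjecture 2 of \cite{KSV2} describes the regular ultrafilters
on $\omega_1$ which violate $\sq$; by the first part there are none.

As to the remaining restrictions, $\lambda^{++}$ cannot be raised in ZFC,
since under $2^\lambda=\lambda^+$ the ultrapower of a countable model has
cardinality $\le\lambda^+$. Conjecture 18 can fail at $\lambda=\aleph_0$
when $2^\lambda>\lambda^+$ \cite{Sh326}. For singular $\lambda$ we give
sufficient conditions for $\sq$, but no exact criterion.

\section{Universality}\label{sec:univ}

Throughout, $\lambda$ is an infinite cardinal and filters are proper. Given
a filter $D$ on $\lambda$, ``for almost all $i$'' means ``for all $i$ in
some member of $D$''. The filter $D$ is \emph{regular} if there are finite
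sets $s(i)\subseteq\lambda$, $i<\lambda$, such that each $\xi<\lambda$
belongs to $s(i)$ for almost all $i$. Whenever $D$ is regular we fix such
sets.

\begin{definition}
Let $\Delta$ be a set of first order formulas, closed under substitution of
variables for variables, and let $\Delta^\pm$ consist of these formulas and
their negations. A sentence is \emph{weakly $\Delta$-existential} if it is
the existential closure of a finite conjunction of members of $\Delta^\pm$.
A \emph{$\Delta$-embedding} is a map preserving all formulas of
$\Delta^\pm$.
\end{definition}

\begin{theorem}\label{first}
Let $\lambda$ be a regular cardinal and $D$ a regular ultrafilter on
$\lambda$. Let $M$ and $N$ be models in a vocabulary of cardinality
$\le\lambda$, with $|M|\le\lambda^+$. If $N$ satisfies all the weakly
$\Delta$-existential sentences that $M$ does, then $M$ has a
$\Delta$-embedding into $N^\lambda/D$.
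\end{theorem}

The case where $\Delta$ contains all formulas is Conjecture 19:

\begin{corollary}\label{univ}
If $\lambda$ is regular, $D$ is a regular ultrafilter on $\lambda$, and $M$
is a model in a vocabulary of cardinality $\le\lambda$, then $M^\lambda/D$
is $\lambda^{++}$-universal.
\end{corollary}

By a \emph{tree order} on $\lambda^+$ we mean a transitive relation
$\prec$, contained in the usual order, in which the predecessors of each
point form a chain. The \emph{height} of a point is the order type of this
chain.

\begin{definition}[\cite{KS1,KS2}]
For a filter $D$ on $\lambda$, the principle $\sq$ states that there are
integers $n_i$ and tree orders $\prec_i$ on $\lambda^+$, for $i<\lambda$,
such that
\begin{enumerate}
\item[(i)] every point has height $<n_i$ in $\prec_i$;
\item[(ii)] if $\beta<\gamma<\lambda^+$, then $\beta\prec_i\gamma$ for
almost all $i$.
\end{enumerate}
\end{definition}

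The sets $u^\gamma_i$ of \cite{KS1} are the sets of $\prec_i$-predecessors
of $\gamma$. The new ingredient in Theorem~\ref{first} is the following.

\begin{lemma}\label{main}
If $\lambda$ is regular and $D$ is a regular ultrafilter on $\lambda$, then
$\sq$ holds.
\end{lemma}

We prove it in the next section. Theorem~\ref{first} follows from it by
\L o\'s's theorem and the next proposition. The proposition is due to
Kennedy and Shelah \cite{KS1}; we include a proof for completeness.

\begin{proposition}\label{emb}
Let $D$ be a regular filter on $\lambda$ satisfying $\sq$, and let $M$, $N$
and $\Delta$ be as in Theorem~\ref{first}. There are functions
$f_a:\lambda\to N$, $a\in M$, such that for every $\varphi\in\Delta^\pm$,
if $M\models\varphi(a_1,\dots,a_k)$, then
$N\models\varphi(f_{a_1}(i),\dots,f_{a_k}(i))$ for almost all $i$.
\end{proposition}

\begin{proof}
Write $M=\{a_\gamma:\gamma<\lambda^+\}$ and
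$\Delta=\{\varphi_\xi:\xi<\lambda\}$, allowing repetitions. Fix $i$ and let
$\Delta_i=\{\varphi_\xi:\xi\in s(i)\}$. Let $\bar a_\gamma$ be the tuple
$\langle a_\beta:\beta\preceq_i\gamma\rangle$. By downward induction on
height, define the \emph{character} of $\gamma$ to be the pair consisting
of the $\Delta_i$-type of $\bar a_\gamma$ and the set of characters of the
immediate $\prec_i$-successors of $\gamma$. As $\Delta_i$ is finite and the
heights are below $n_i$, there are finitely many characters.

Hence there is a finite, downward closed $T\subseteq\lambda^+$ with the
following properties. Every character of a root is the character of a root
in $T$. For $\gamma\in T$, every character of an immediate successor of
$\gamma$ is the character of an immediate successor of $\gamma$ in $T$. By
induction on height we obtain a map $r:\lambda^+\to T$ which preserves
characters, roots and the relation of immediate succession.

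The $\Delta_i$-type of $\langle a_\beta:\beta\in T\rangle$ is finite, so by
hypothesis some $\langle b_\beta:\beta\in T\rangle$ realizes it in $N$. Put
$f_\gamma(i)=b_{r(\gamma)}$. Then
$\langle f_\beta(i):\beta\preceq_i\gamma\rangle$ has the same
$\Delta_i$-type as $\bar a_{r(\gamma)}$, and hence as $\bar a_\gamma$.

Given $\xi<\lambda$ and $\beta_1,\dots,\beta_k<\gamma$, for almost all $i$
we have $\varphi_\xi\in\Delta_i$ and $\beta_1,\dots,\beta_k\prec_i\gamma$.
For these $i$, the formula $\varphi_\xi$ has the same truth value at
$(a_{\beta_1},\dots,a_{\beta_k})$ as at
$(f_{\beta_1}(i),\dots,f_{\beta_k}(i))$. So we may let $f_a=f_\beta$, where
$\beta$ is least with $a=a_\beta$.
\end{proof}

If $\Delta$ is the set of atomic formulas, then $a\mapsto f_a/D$ is an
embedding of $M$ into the reduced power $N^\lambda/D$, whether or not $D$
is an ultrafilter.

\section{Proof of Lemma \ref{main}}\label{sec:main}

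We start from trees whose heights need not be finite. Consider the
following statement.
\begin{itemize}
\item[$\mathcal T_\lambda$:] There are a limit ordinal $\theta\le\lambda$
and tree orders $<_\xi$ on $\lambda^+$, for $\xi<\theta$, such that every
point has height $<\lambda$ in every $<_\xi$, and whenever
$\beta<\gamma<\lambda^+$ we have $\beta<_\xi\gamma$ for all sufficiently
large $\xi<\theta$.
\end{itemize}
For regular $\lambda$ this is a well known consequence of the existence of
subadditive colourings (see \cite[Chapter 9]{To}). A version with clubs in
place of final segments is used in \cite{KSV2}. Here is a direct proof.

\begin{lemma}\label{trees}
If $\lambda$ is regular, then $\mathcal T_\lambda$ holds with
$\theta=\lambda$.
\end{lemma}

\begin{proof}
We define the predecessors of $\gamma$ in all the orders $<_\xi$ by
induction on $\gamma$. Given $\gamma>0$, fix an increasing sequence
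$\langle\gamma_\nu:\nu<\mu\rangle$ in $\gamma$, with $\mu\le\lambda$, such
that every $\beta<\gamma$ is at most some $\gamma_\nu$. For $\xi<\lambda$
let $\mu(\xi)$ be the largest $\mu'\le\min(\xi,\mu)$ for which
$\{\gamma_\nu:\nu<\mu'\}$ is a $<_\xi$-chain. Put $\beta<_\xi\gamma$ iff
$\beta\le_\xi\gamma_\nu$ for some $\nu<\mu(\xi)$. These $\beta$ form a
downward closed $<_\xi$-chain, and there are fewer than $\lambda$ of them
since $\lambda$ is regular.

Let $\beta<\gamma$ and choose $\nu$ with $\beta\le\gamma_\nu$. The set
$\{\beta\}\cup\{\gamma_{\nu'}:\nu'\le\nu\}$ has cardinality $<\lambda$. By
the induction hypothesis and regularity, it is a $<_\xi$-chain for all
sufficiently large $\xi>\nu$. For these $\xi$ we have $\mu(\xi)>\nu$, and
so $\beta<_\xi\gamma$.
\end{proof}

The next lemma allows us to look for a chain made of ordinals that vary
with $i$. All that matters is that they are cofinal in $\lambda^+$.

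\begin{lemma}\label{glue}
Let $D$ be a regular filter on $\lambda$ and let
$\langle\gamma_\alpha:\alpha<\lambda^+\rangle$ be strictly increasing in
$\lambda^+$. Suppose there are finite sets $w_\alpha(i)\subseteq\lambda^+$
such that
\begin{enumerate}
\item[\rm(a)] for each $\alpha$, for almost all $i$, we have
$0<|w_\alpha(i)|\le|s(i)|^2$ and
$\gamma_\alpha\le\max w_\alpha(i)<\gamma_{\alpha+1}$;
\item[\rm(b)] for each $\alpha<\alpha'$, for almost all $i$, the set
$w_\alpha(i)$ is an initial segment of $w_{\alpha'}(i)$.
\end{enumerate}
Then $\sq$ holds.
\end{lemma}

\begin{proof}
At those $i$ where the condition in (a) fails, replace $w_\alpha(i)$ by
$\{\gamma_\alpha\}$. This preserves (b). Now, for every $i$, the ordinal
$\max w_\alpha(i)$ is a strictly increasing function of $\alpha$. Let
$\alpha\prec_i\alpha'$ iff $w_\alpha(i)$ is a proper initial segment of
$w_{\alpha'}(i)$. This is a tree order in which all heights are at most
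$|s(i)|^2$. By (b), if $\alpha<\alpha'$ then $\alpha\prec_i\alpha'$ for
almost all $i$.
\end{proof}

\begin{proposition}\label{key}
Assume $\mathcal T_\lambda$. Then $\sq$ holds for every regular ultrafilter
$D$ on $\lambda$.
\end{proposition}

\begin{proof}
Let $\hgt_\eta(\beta)$ be the height of $\beta$ in $<_\eta$. For
$\gamma<\lambda^+$, $i<\lambda$ and $\xi<\theta$, let $z_\gamma(i,\xi)$ be
the set of all $\beta\le\gamma$ such that for some $\eta\in s(i)$,
\[
\xi\le\eta<\theta,\qquad \beta\le_\eta\gamma,\qquad
\hgt_\eta(\beta)\in s(i).
\]
Call a function $g:\lambda\to\theta$ \emph{unbounded} if for each
$\xi<\theta$ we have $g(i)\ge\xi$ for almost all $i$. We record three
facts.
\begin{enumerate}
\item[(1)] $|z_\gamma(i,\xi)|\le|s(i)|^2$, and
$z_\gamma(i,\xi')\subseteq z_\gamma(i,\xi)$ if $\xi\le\xi'$.
\item[(2)] If $g$ is unbounded and $\beta\le\gamma$, then for almost all
$i$,
\[
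z_\beta(i,\xi)=z_\gamma(i,\xi)\cap(\beta+1)\quad\text{for all }\xi\ge g(i).
\]
\item[(3)] For each $\gamma$ there is an unbounded $g_\gamma$ such that,
for almost all $i$, we have $g_\gamma(i)\in s(i)$ and
$\gamma\in z_\gamma(i,g_\gamma(i))$.
\end{enumerate}
For (1), note that a point $\beta\le_\eta\gamma$ is determined by $\eta$
and $\hgt_\eta(\beta)$. For (2), note that for almost all $i$ we have
$\beta\le_\eta\gamma$ for every $\eta\ge g(i)$. For such $\eta$ and any
$\beta'\le\beta$, the relations $\beta'\le_\eta\beta$ and
$\beta'\le_\eta\gamma$ are equivalent. For (3), let $g_\gamma(i)$ be the
largest $\eta\in s(i)\cap\theta$ with $\hgt_\eta(\gamma)\in s(i)$, and $0$
if there is none. Each fixed $\eta<\theta$ has this property for almost all
$i$, because $\eta$ and $\hgt_\eta(\gamma)$ are both less than $\lambda$.
So $g_\gamma$ is as required.

We now produce the data of Lemma~\ref{glue}, distinguishing two cases.

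\medskip\noindent
\emph{Case 1: There is an unbounded $g$ such that for every
$\beta<\lambda^+$ there is $\delta<\lambda^+$ with
$z_\delta(i,g(i))\not\subseteq\beta$ for almost all $i$.}

Choose an increasing sequence $\langle\gamma_\alpha:\alpha<\lambda^+\rangle$
and ordinals $\delta_\alpha\in[\gamma_\alpha,\gamma_{\alpha+1})$ such that
$z_{\delta_\alpha}(i,g(i))\not\subseteq\gamma_\alpha$ for almost all $i$.
Let $w_\alpha(i)=z_{\delta_\alpha}(i,g(i))$. Then (a) follows from (1) and
the choice of $\delta_\alpha$, and (b) follows from (2).

\medskip\noindent
\emph{Case 2: Otherwise.}

Since $D$ is an ultrafilter, for each unbounded $g$ there is
$\beta(g)<\lambda^+$ such that for every $\delta<\lambda^+$ we have
$z_\delta(i,g(i))\subseteq\beta(g)$ for almost all $i$. Choose a strictly
increasing sequence $\langle\gamma_\alpha:\alpha<\lambda^+\rangle$ with
$\gamma_{\alpha+1}\ge\beta(g_{\gamma_\alpha})$. In this case we collect the
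points at which the sets $z$ stop:
\[
w_\alpha(i)=\{\max z_{\gamma_{\alpha+1}}(i,\xi):\xi\in s(i),\
g_{\gamma_\alpha}(i)\le\xi<\theta,\
z_{\gamma_{\alpha+1}}(i,\xi)\ne\emptyset\}.
\]

To check (a), write $g=g_{\gamma_\alpha}$ and $\delta=\gamma_{\alpha+1}$.
Clearly $|w_\alpha(i)|\le|s(i)|$. By (2), (3) and the choice of $\delta$,
for almost all $i$ we have $g(i)\in s(i)$ and
$\gamma_\alpha\in z_\delta(i,g(i))\subseteq\delta$. By (1), for these $i$,
\[
\max w_\alpha(i)=\max z_\delta(i,g(i))\in[\gamma_\alpha,\gamma_{\alpha+1}).
\tag{4}
\]

To check (b), let $\alpha<\alpha'$, $g'=g_{\gamma_{\alpha'}}$ and
$\delta'=\gamma_{\alpha'+1}$. For almost all $i$ we have
$z_{\delta'}(i,g(i))\subseteq\delta$, and so by (1) and (2),
\[
z_{\delta'}(i,\xi)=z_\delta(i,\xi)\subseteq\delta
\quad\text{for all }\xi\ge g(i). \tag{5}
\]
Also $\gamma_{\alpha'}\in z_{\delta'}(i,g'(i))$ for almost all $i$. Fix an
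$i$ for which this, (4) and (5) hold. As $\gamma_{\alpha'}\ge\delta$, (5)
shows that $g'(i)<g(i)$. So $w_{\alpha'}(i)$ consists of the elements of
$w_\alpha(i)$, which come from the $\xi\ge g(i)$, together with the
ordinals $\max z_{\delta'}(i,\xi)$ for $\xi\in s(i)\cap[g'(i),g(i))$. By
(1), (5) and (4), each of the latter is at least
$\max z_{\delta'}(i,g(i))=\max w_\alpha(i)$. Thus $w_\alpha(i)$ is an
initial segment of $w_{\alpha'}(i)$.
\end{proof}

Lemma~\ref{trees} and Proposition~\ref{key} together prove
Lemma~\ref{main}, and with it Theorem~\ref{first}.

Proposition~\ref{key} also applies to singular $\lambda$. Shelah's
principle $\mathcal S_\lambda$ (\cite{Sh269}, see \cite[Section 4]{KS1})
asserts that the usual order of $\lambda^+$ is the union of an increasing
sequence of $\cf(\lambda)$ tree orders, each of height $<\lambda$. It
implies $\mathcal T_\lambda$. So for singular $\lambda$ the conclusions of
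Theorem~\ref{first} and Corollary~\ref{univ} follow from
$\mathcal S_\lambda$, without the assumption that $\lambda$ is a strong
limit.

\section{Is an ultrafilter needed for Lemma \ref{main}?}\label{sec:filters}

The proof above used that $D$ is an ultrafilter only at the beginning of
Case 2. In this section we show that this use can be avoided under
$\square_\lambda$, but not in ZFC.

Recall that a $\square_\lambda$-sequence, for uncountable $\lambda$,
assigns to each limit $\delta<\lambda^+$ a club $C_\delta\subseteq\delta$
of order type $\le\lambda$, so that $C_\beta=C_\delta\cap\beta$ whenever
$\beta<\delta$ is a limit point of $C_\delta$.

\begin{theorem}\label{square}
If $\lambda$ is uncountable and $\square_\lambda$ holds, then $\sq$ holds
for every regular filter $D$ on $\lambda$.
\end{theorem}

\begin{proof}
Let $s$ range over the finite subsets of $\lambda$, and let ``for all large
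$s$'' mean ``for all $s$ containing some fixed finite set''. It suffices to
find tree orders $\prec_s$ on $\lambda^+$, with heights bounded by an
integer depending only on $s$, such that each pair $\beta<\delta$ satisfies
$\beta\prec_s\delta$ for all large $s$. We can then take $\prec_i$ to be
$\prec_{s(i)}$.

Let $C_\delta(\eta)$ be the $\eta$-th element of $C_\delta$, and let
$C'_\delta$ be the set of limit points of $C_\delta$ below $\delta$. If
$\delta$ is not a limit, put $C'_\delta=\emptyset$. For $\xi<\lambda$
define $h_0(\xi)=0$, $h_{\delta+1}(\xi)=h_\delta(\xi)+1$, and for limit
$\delta$,
\[
h_\delta(\xi)=\sup\{h_{C_\delta(\eta)}(\xi):\eta\le\xi,\
\eta<\otp C_\delta\}.
\]
By induction on $\delta$ we have
$h_\delta(\xi)<(|\xi|+\aleph_0)^+\le\lambda$, and if $\beta<\delta$ then
$h_\beta(\xi)<h_\delta(\xi)$ for all sufficiently large $\xi$. If
$\beta\in C'_\delta$, then $h_\beta(\xi)\le h_\delta(\xi)$ for all $\xi$,
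because $C_\beta$ is an initial segment of $C_\delta$.

For $s=\{\xi_0<\dots<\xi_{m-1}\}$ put
\[
v_\delta(s)=\sum_{k<m}|s\cap h_\delta(\xi_k)|\,(m+1)^k<(m+1)^m.
\]
Then:
\begin{enumerate}
\item[(v1)] if $\beta\in C'_\delta$, then $v_\beta(s)\le v_\delta(s)$ for
all $s$;
\item[(v2)] if $\beta<\delta$, then $v_\beta(s)<v_\delta(s)$ for all large
$s$.
\end{enumerate}
For (v2), choose $\xi$ with $h_\beta<h_\delta$ on $[\xi,\lambda)$, and let
$s$ contain $\xi$ and $h_\beta(\xi)$. In base $m+1$, the digit of
$v_\beta(s)$ corresponding to $\xi$ is smaller than that of $v_\delta(s)$,
and the more significant digits are no larger.

Let $P_\delta(s)=\{\beta\in C'_\delta:\otp C_\beta\in s\}$. Then
$|P_\delta(s)|\le|s|$, and $P_\beta(s)=P_\delta(s)\cap\beta$ for
$\beta\in C'_\delta$. We define the orders $\prec_s$ by induction on
$\delta$, either making $\delta$ a root or giving it a \emph{parent}, that
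is, an immediate predecessor. Writing $\hgt_s$ for height in $\prec_s$, we
maintain:
\begin{enumerate}
\item[(A)] $\beta\prec_s\delta$ for all $s$ and all $\beta\in P_\delta(s)$;
\item[(B)] $\hgt_s(\delta)\le(|s|+1)\,v_\delta(s)+|P_\delta(s)|$ for all
$s$;
\item[(C)] if $\beta<\delta$, then $\beta\prec_s\delta$ for all large $s$.
\end{enumerate}
The \emph{default} choice at $s$ makes $\delta$ a root if
$P_\delta(s)=\emptyset$, and otherwise gives it the parent
$\beta=\max P_\delta(s)$. In the latter case
$P_\delta(s)=P_\beta(s)\cup\{\beta\}$. So by (v1) and the induction
hypothesis, the default always satisfies (A) and (B).

\medskip\noindent
\emph{Case 1: $\delta=0$, or $C'_\delta$ is cofinal in $\delta$.} Use the
default for every $s$. Given $\beta<\delta$, take $\beta'\in C'_\delta$
above $\beta$. For all large $s$ we have $\beta\prec_s\beta'$ and
$\beta'\in P_\delta(s)$. This gives (C).

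\medskip\noindent
\emph{Case 2: Otherwise.} Then $\delta$ is a successor or has cofinality
$\omega$, and $C'_\delta$ is empty or has a maximum. Choose
$\delta_0\le\delta_1\le\dots<\delta$ such that every $\beta<\delta$ is at
most some $\delta_k$, with $\delta_0=\max C'_\delta$ if
$C'_\delta\ne\emptyset$. Call $k\le|s|$ \emph{admissible} for $s$ if
\[
\delta_0\preceq_s\delta_1\preceq_s\dots\preceq_s\delta_k
\quad\text{and}\quad v_{\delta_k}(s)<v_\delta(s).
\]
If no $k$ is admissible, use the default. Otherwise the parent of $\delta$
is $\delta_k$, for the largest admissible $k$. Then (A) holds because
$P_\delta(s)\subseteq P_{\delta_0}(s)\cup\{\delta_0\}$, and (B) holds
because
\[
\hgt_s(\delta)=\hgt_s(\delta_k)+1\le(|s|+1)(v_\delta(s)-1)+|s|+1.
\]
For (C), let $\beta\le\delta_l$. By (v2) and the induction hypothesis, for
all large $s$ the number $l$ is admissible and $\beta\preceq_s\delta_l$.
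For these $s$ we get
$\beta\preceq_s\delta_l\preceq_s\delta_k\prec_s\delta$.

\medskip
This completes the construction. By (B), all heights in $\prec_s$ are less
than $(|s|+1)^{|s|+1}$.
\end{proof}

We turn to the negative result. Theorem 4 of \cite{KS2} states that the
embedding property of Proposition~\ref{emb} conversely implies $\sq$. We
were unable to verify the coherence step in the proof of that implication,
so we do not use it, and we refute the embedding property itself.

\begin{theorem}\label{mitchell}
Let $\kappa$ be a Mahlo cardinal. In the extension by Mitchell's forcing
which makes $\kappa=\aleph_2$, there are models $N\preccurlyeq M$ in a
relational vocabulary of cardinality $\aleph_1$, with $|N|=\aleph_1$ and
$|M|=\aleph_2$, such that for no filter $D$ on $\omega_1$ generated by
$\aleph_1$ sets is there a homomorphism from $M$ into $N^{\omega_1}/D$.
\end{theorem}

There are regular filters of this kind: identify $\omega_1$ with the set of
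its finite subsets, and take the filter generated by the sets
$\{s:\xi\in s\}$, $\xi<\omega_1$.

A \emph{marked sequence} is a sequence
$\langle(\beta_\nu,\varepsilon_\nu,d_\nu):\nu<\mu\rangle$ with
$\mu\le\omega_1$, where the $\beta_\nu<\omega_2$ are strictly increasing,
$\varepsilon_\nu\in\{0,1\}$, each $d_\nu$ is a countable (possibly finite)
subset of $\omega_2$, and
\[
\beta_\nu\in d_{\nu'}\iff\varepsilon_\nu=1\qquad\text{for }\nu<\nu'<\mu.
\]
We say that it \emph{marks} $\beta_\nu$ with $\varepsilon_\nu$. Let
$\mathbb R$ be the forcing of marked sequences of countable length, ordered
by end-extension. It is $\sigma$-closed. A condition can be extended by one
entry so as to mark any ordinal above its previous marks with either value.
If $2^{\aleph_0}=\aleph_2$, each condition has exactly $2^{\aleph_0}$
immediate successors. In that case $\mathbb R$ is isomorphic to the tree
${}^{<\omega_1}({}^\omega2)$, and so is equivalent to $\Add(\omega_1,1)$.

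The next lemma is a variation on the branch lemmas of Silver and Mitchell
\cite{Mi}, and like them it is proved by building a tree of conditions.

\begin{lemma}\label{nothread}
Assume that $2^{\aleph_0}=\aleph_2$, and that for any $\aleph_1$ dense
subsets of ${}^{<\omega}\omega$ some branch meets them all. Suppose we are
given
\begin{itemize}
\item sets $A_\xi\subseteq\omega_1$, $\xi<\omega_1$, with the finite
intersection property;
\item a function $e:\omega_1\times\omega_1\to2$;
\item functions $f_\beta,f^*_d:\omega_1\to\omega_1$, for $\beta<\omega_2$
and countable $d\subseteq\omega_2$.
\end{itemize}
Let $\mathbb C$ be the forcing of finite partial functions from some set to
$2$, and let $\mathbb T$ be $\sigma$-closed. Force with
$\mathbb C\times\mathbb R\times\mathbb T$, and let
$\langle(\beta_\nu,\varepsilon_\nu,d_\nu):\nu<\omega_1\rangle$ be the
generic marked sequence. Then in the extension there are no ordinals
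$\xi_\nu<\omega_1$, $\nu<\omega_1$, such that
\[
e\bigl(f_{\beta_\nu}(i),f^*_{d_{\nu'}}(i)\bigr)=\varepsilon_\nu
\quad\text{whenever }\nu<\nu'\text{ and }i\in A_{\xi_\nu}\cap A_{\xi_{\nu'}}.
\tag{$*$}
\]
\end{lemma}

\begin{proof}
Let $\mathbb Q=\mathbb R\times\mathbb T$. The length and the marks of a
condition in $\mathbb Q$ are those of its $\mathbb R$-part. Suppose that
$(p^*,q_\emptyset)\in\mathbb C\times\mathbb Q$ forces $(*)$ for a sequence
of names $\dot\xi_\nu$. Take a countable $\mathcal N\preccurlyeq H(\chi)$,
with $\chi$ large, containing all these objects. List the conditions of
$\mathbb C\cap\mathcal N$ below $p^*$ as $\langle p^n:n<\omega\rangle$,
each infinitely often.

We construct $q_\sigma\in\mathbb Q\cap\mathcal N$ for
$\sigma\in{}^{<\omega}\omega$. We treat the nodes $\sigma$ in a list of
order type $\omega$ in which each node comes after its proper initial
segments. When $\sigma$ is treated we choose the whole sequence
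$\langle q_{\sigma^\frown k}:k<\omega\rangle$, as an element of
$\mathcal N$. So at this point there is $\gamma\in\mathcal N\cap\omega_2$
above all the ordinals marked by conditions chosen earlier. The following
choices are made in $\mathcal N$.

Let $\nu_\sigma$ be the length of $q_\sigma$. For each
$\beta\in[\gamma,\omega_2)$ and $\varepsilon<2$ choose
\[
(p_{\beta,\varepsilon},q_{\beta,\varepsilon})\le(p^{|\sigma|},q_\sigma)
\]
which decides $\dot\xi_{\nu_\sigma}$ and whose entry number $\nu_\sigma$
marks $\beta$ with $\varepsilon$. There are an unbounded
$B\subseteq\omega_2$ and $\xi^0_\sigma,\xi^1_\sigma<\omega_1$ such that the
value decided is $\xi^\varepsilon_\sigma$ for all $\beta\in B$ and
$\varepsilon<2$. Choose $\beta_{\sigma,k}\in B$, $k<\omega$, so that
$\beta_{\sigma,k+1}$ is above all the ordinals marked by
$q_{\beta_{\sigma,k},0}$ or $q_{\beta_{\sigma,k},1}$. Since
$2^{\aleph_0}>\aleph_1$, there is $y_\sigma\in{}^\omega2$ different from
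each of the sequences
\[
\langle e(f_{\beta_{\sigma,k}}(i),z):k<\omega\rangle,\qquad i,z<\omega_1.
\]
Let $(p_{\sigma^\frown k},q_{\sigma^\frown k})$ be
$(p_{\beta,\varepsilon},q_{\beta,\varepsilon})$ for $\beta=\beta_{\sigma,k}$
and $\varepsilon=y_\sigma(k)$. This ends the construction.

The ordinals newly marked by $q_{\sigma^\frown k}$ lie in
$[\beta_{\sigma,k},\beta_{\sigma,k+1})$. These intervals are pairwise
disjoint and lie above the marks of $q_\emptyset$. So no ordinal receives
both marks from the conditions $q_\sigma$. Let $d$ be the countable set of
ordinals which some $q_\sigma$ marks with $1$.

For $\xi<\omega_1$ and $p\le p^*$ in $\mathbb C\cap\mathcal N$, let
$X_{\xi,p}$ be the set of nodes $\sigma^\frown k$ such that
$p^{|\sigma|}=p$ and
\[
e\bigl(f_{\beta_{\sigma,k}}(i),f^*_d(i)\bigr)\ne y_\sigma(k)
\quad\text{for some }i\in A_\xi\cap A_{\xi^0_\sigma}\cap A_{\xi^1_\sigma}.
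\]
This set is dense. Indeed, any node extends to a $\sigma$ with
$p^{|\sigma|}=p$. Pick any $i$ in the intersection. The choice of
$y_\sigma$, applied to $z=f^*_d(i)$, then provides $k$.

Let $b\in{}^\omega\omega$ meet all the sets $X_{\xi,p}$. The union of the
$\mathbb R$-parts of the conditions $q_{b\rest n}$ is a marked sequence of
some countable length $\nu'$. By the definition of $d$, we can append to it
an entry with third coordinate $d$. Together with a lower bound of the
$\mathbb T$-parts, this gives a lower bound $q$ of the $q_{b\rest n}$ which
forces $d_{\nu'}=d$. Take $(p',q')\le(p^*,q)$ forcing
$\dot\xi_{\nu'}=\xi$ for some $\xi$, and let $p$ be the restriction of $p'$
to the coordinates in $\mathcal N$.

Some initial segment $\sigma^\frown k$ of $b$ belongs to $X_{\xi,p}$. The
condition $p_{\sigma^\frown k}$ extends $p$ and lies in $\mathcal N$, so it
is compatible with $p'$. Now $(p'\cup p_{\sigma^\frown k},q')$ forces that
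$(*)$ fails for the pair $\nu_\sigma<\nu'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mitchell}]
We use Mitchell's forcing $\mathbb M$ \cite{Mi} as presented in
\cite[Section 2]{Ab}. A condition is a pair $(p,q)$, where
$p\in\Add(\omega,\kappa)$, and $q$ assigns to countably many $\beta<\kappa$
an $\Add(\omega,\beta)$-name for a condition in $\Add(\omega_1,1)$. We put
$(p',q')\le(p,q)$ if $p'\le p$ and $p'\rest\beta$ forces
$q'(\beta)\le q(\beta)$ for all $\beta\in\operatorname{dom}q\subseteq
\operatorname{dom}q'$. Let $G$ be generic, and let $\mathbb M_\alpha$ and
$G_\alpha$ be the restrictions to $\alpha$. For inaccessible
$\alpha\le\kappa$ and $W=V[G_\alpha]$, the following facts are standard.
\begin{enumerate}
\item[(M1)] $\mathbb M_\alpha$ is $\alpha$-c.c., has cardinality $\alpha$
and preserves $\omega_1$. In $W$ we have
$2^{\aleph_0}=2^{\aleph_1}=\aleph_2=\alpha$, and every real of $W$ lies in
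the extension of $V$ by the Cohen part $\Add(\omega,\alpha)$.
\item[(M2)] If $\alpha<\kappa$, then $V[G]$ is contained in a generic
extension of $W$ by a product
$\mathbb C\times\Add(\omega_1,1)\times\mathbb T$, where $\mathbb C$ is
Cohen forcing and $\mathbb T$ is $\sigma$-closed in $W$, in such a way that
the generic for the middle factor belongs to $V[G]$.
\end{enumerate}
In (M2), the quotient $\mathbb M/G_\alpha$ is equivalent to Mitchell's
forcing on $[\alpha,\kappa)$ as defined in $W$. The middle factor is the
coordinate $q(\alpha)$, and $\mathbb T$ is the term forcing for the
coordinates $q(\beta)$ with $\beta>\alpha$.

By (M1), any $\aleph_1$ dense subsets of ${}^{<\omega}\omega$ in $W$ all
lie in the extension by $\Add(\omega,\beta)$ for a single $\beta<\alpha$,
and a later Cohen real gives a branch meeting them. So $W$ satisfies the
assumptions of Lemma~\ref{nothread}.

Work in $V[G]$. The universe of $M$ is the disjoint union of $\omega_2$,
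the set of countable subsets of $\omega_2$, and the set of marked sequences
of length $\omega_1$. It has cardinality $\aleph_2$ by (M1). There are
binary relations $E$, $B_{\nu,\varepsilon}$ and $R_\nu$, for $\nu<\omega_1$
and $\varepsilon<2$. The relation $E$ is membership between the first two
sorts. For a marked sequence $x$ whose entry number $\nu$ is
$(\beta,\varepsilon,d)$, the relations $B_{\nu,\varepsilon}(x,\beta)$ and
$R_\nu(x,d)$ hold, and there are no other instances. Let
$N\preccurlyeq M$ have cardinality $\aleph_1$. Identify its universe with
$\omega_1$, and let $e$ be the characteristic function of $E^N$. By
elementarity, for $\nu<\nu'$,
\[
\text{if }N\models B_{\nu,\varepsilon}(x,y)\wedge R_{\nu'}(x,z),
\text{ then }e(y,z)=\varepsilon. \tag{$**$}
\]

Let $D$ be a filter on $\omega_1$ with base $\{A_\xi:\xi<\omega_1\}$, and
suppose there is a homomorphism $M\to N^{\omega_1}/D$. Let $f_\beta$,
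$f^*_d$ and $f^{**}_x$ represent the images of the elements $\beta$, $d$
and $x$ of the three sorts.

We reflect these data. By the $\kappa$-c.c., countable subsets of $\kappa$
and functions from $\omega_1$ to $\omega_1$ have nice names in $V_\kappa$.
In $V$, let $F$ assign to each $\beta<\kappa$ a nice name for $f_\beta$,
and to each nice name $\dot d$ for a countable subset of $\kappa$ a nice
name for $f^*_{\dot d}$. Since $\kappa$ is Mahlo, there is an inaccessible
$\alpha<\kappa$ such that $V_\alpha$ is closed under $F$ and contains names
for $e$ and $\langle A_\xi:\xi<\omega_1\rangle$. Let $W=V[G_\alpha]$. By
the $\alpha$-c.c., every countable $d\subseteq\alpha$ in $W$ has a nice
name in $V_\alpha$. Evaluating $F\rest V_\alpha$ by $G_\alpha$, we see that
$W$ contains
\[
e,\qquad\langle A_\xi:\xi<\omega_1\rangle,\qquad
\langle f_\beta:\beta<\alpha\rangle,\qquad
\langle f^*_d:d\in([\alpha]^{\le\aleph_0})^W\rangle.
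\]

In $W$ the forcing $\Add(\omega_1,1)$ is equivalent to $\mathbb R$. So by
(M2), $V[G]$ is contained in an extension of $W$ by
$\mathbb C\times\mathbb R\times\mathbb T$ whose generic marked sequence
$x=\langle(\beta_\nu,\varepsilon_\nu,d_\nu):\nu<\omega_1\rangle$ belongs to
$V[G]$. Thus $x$ is an element of $M$. For each $\nu$ choose $\xi_\nu$ such
that for all $i\in A_{\xi_\nu}$,
\[
N\models B_{\nu,\varepsilon_\nu}(f^{**}_x(i),f_{\beta_\nu}(i))\wedge
R_\nu(f^{**}_x(i),f^*_{d_\nu}(i)).
\]
By $(**)$, the sequence $\langle\xi_\nu:\nu<\omega_1\rangle$ satisfies
$(*)$. This contradicts Lemma~\ref{nothread}, applied in $W$.
\end{proof}

\begin{corollary}\label{equi}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item[\rm(a)] There is a Mahlo cardinal.
\item[\rm(b)] There are a regular filter $D$ on $\omega_1$ and models
$M\equiv N$ in a vocabulary of cardinality $\le\aleph_1$, with
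$|M|\le\aleph_2$, such that $M$ does not embed into $N^{\omega_1}/D$.
\item[\rm(c)] $\square^{\rm fin}_{\aleph_1,D}$ fails for some regular
filter $D$ on $\omega_1$.
\end{enumerate}
In {\rm(b)} and {\rm(c)} one may require that $D$ be generated by
$\aleph_1$ sets.
\end{corollary}

\begin{proof}
Theorem~\ref{mitchell} produces a model of (b), with such a $D$, from (a).
By Proposition~\ref{emb}, (b) implies (c) for the same $D$. By
Theorem~\ref{square}, (c) implies that $\square_{\omega_1}$ fails. By a
theorem of Jensen \cite{Je}, $\omega_2$ is then a Mahlo cardinal in $L$.
\end{proof}

In the model of Theorem~\ref{mitchell}, then, there is a regular filter on
$\omega_1$ which violates $\sq$, although by Lemma~\ref{main} every
ultrafilter extending it satisfies $\sq$.

\section{Ehrenfeucht--Fra\"\i ss\'e games}

In this section vocabularies are relational; function symbols may be
replaced by their graphs. In each round of the
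\emph{Ehrenfeucht--Fra\"\i ss\'e game of length $\gamma$} on two models,
Player I picks an element of either model and Player II answers with an
element of the other. Player II wins if after $\gamma$ rounds the chosen
pairs form a partial isomorphism. The passage from $\sq$ to a winning
strategy in the following proof is that of \cite{KS1}.

\begin{theorem}\label{second}
Let $D$ be a regular filter on $\lambda$. Assume either that $\lambda$ is
regular and $D$ is an ultrafilter, or that $\lambda$ is uncountable and
$\square_\lambda$ holds. Let $M_i\equiv N_i$, $i<\lambda$, be models in a
common vocabulary of cardinality $\le\lambda$. Then Player II has a winning
strategy in the game of length $\lambda^+$ on $\prod_iM_i/D$ and
$\prod_iN_i/D$.
\end{theorem}

\begin{proof}
By Lemma~\ref{main} or Theorem~\ref{square}, there are $n_i$ and $\prec_i$
witnessing $\sq$. List the vocabulary as $\{Q_\xi:\xi<\lambda\}$ and let
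$L_i=\{Q_\xi:\xi\in s(i)\}$. As $L_i$ is finite and $M_i\equiv N_i$, Player
II has a winning strategy $\sigma_i$ in the game of length $n_i$ on the
$L_i$-reducts of $M_i$ and $N_i$.

Let $f_\gamma\in\prod_iM_i$ and $g_\gamma\in\prod_iN_i$ denote the
representatives which Player II fixes for the two moves of round $\gamma$.
She ensures that for every $i$, the sequence
$\langle(f_\beta(i),g_\beta(i)):\beta\preceq_i\gamma\rangle$ is a partial
play following $\sigma_i$. This is possible in round $\gamma$. The pairs
with $\beta\prec_i\gamma$ form such a play, by the induction hypothesis for
the largest of these $\beta$ if there is one, and fewer than $n_i$ rounds
have been used. So $\sigma_i$ supplies an answer to the $i$-th coordinate
of the move of Player I.

Given $\xi<\lambda$ and $\beta_1,\dots,\beta_k<\gamma<\lambda^+$, for
almost all $i$ we have $Q_\xi\in L_i$ and
$\beta_1,\dots,\beta_k\prec_i\gamma$. For these $i$, the relation $Q_\xi$
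holds of $(f_{\beta_1}(i),\dots,f_{\beta_k}(i))$ iff it holds of
$(g_{\beta_1}(i),\dots,g_{\beta_k}(i))$. The same applies to equality.
Hence the pairs $(f_\gamma/D,g_\gamma/D)$ form a partial isomorphism.
\end{proof}

The conclusion fails for the models and filters of Theorem~\ref{mitchell}.
If Player I enumerated the diagonal copy of $M$ in $M^{\omega_1}/D$, a
winning strategy for Player II would embed $M$ into $N^{\omega_1}/D$.

If $2^\lambda=\lambda^+$ and the factors have cardinality $\le\lambda^+$,
then both reduced products have cardinality $\le\lambda^+$. Player I can
then enumerate both, and a winning strategy for Player II yields an
isomorphism. We obtain Conjecture 18 of \cite{CK} in the following form.

\begin{corollary}
Let $\lambda$ be regular with $2^\lambda=\lambda^+$, and let $D$ be a
regular ultrafilter on $\lambda$. If $M_i\equiv N_i$, $i<\lambda$, are
models of cardinality $\le\lambda^+$ in a common vocabulary of cardinality
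$\le\lambda$, then $\prod_iM_i/D\cong\prod_iN_i/D$.
\end{corollary}

\end{document}
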